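\documentclass[reqno, 10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2cm, bottom=2cm, left=3.3cm, right=3.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bz}{\mathbf z}
\newcommand{\half}{\tfrac12}
\newcommand{\reg}{\int^{\mathrm{reg}}}

\begin{document}

\title[The fourth moment on hyperbolic 3-manifolds]{The fourth moment of Eisenstein series and dihedral forms on hyperbolic 3-manifolds}
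\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that truncated Eisenstein series on Bianchi manifolds have $L^4$-norm $O(T^\epsilon)$, where $T$ is the spectral parameter. We prove the same for dihedral Maass cusp forms on congruence hyperbolic $3$-manifolds defined over an imaginary quadratic field, compact or not. Up to the factor $T^\epsilon$, this is the size predicted by the Random Wave Conjecture. In dimension three, $4$ is Sogge's critical exponent, and both local analysis and the spectral large sieve give only $T^{1/4}$. The proof uses two self-improving reciprocity inequalities for thin families of $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

Berry's Random Wave Conjecture \cite{Be} models an eigenfunction of large spectral parameter $T$ on a hyperbolic manifold by a Gaussian random field. Hejhal and Rackner \cite{HR} extended the prediction to Eisenstein series. On the modular surface and its congruence covers, much is now known about the fourth moment. Progress came first for the two families whose adjoint $L$-function factors. Upper bounds of the predicted strength are due to Spinu \cite{Sp} and Humphries \cite{H} for Eisenstein series, and to Luo \cite{Lu} for dihedral forms. The Gaussian asymptotic was then proved by Humphries and Khan \cite{HK1} for dihedral forms, and by Djankovi\'c and Khan \cite{DK} for truncated Eisenstein series. For general Hecke-Maass cusp forms of level one, Ki \cite{Ki} proved the bound $T^\epsilon$, and Zhu \cite{Zh} has recently obtained the asymptotic.

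All of these results lie below Sogge's critical exponent $2(n+1)/(n-1)$, which equals $6$ for surfaces. In dimension $n=3$ the critical exponent is $4$, so the fourth moment there is the geometric counterpart of the sixth moment on a surface. The difference is also visible in the associated mean value of $L$-functions. On a surface it has $T^2$ terms of conductor $T^8$, which is within the range of the large sieve. On a $3$-manifold it has only $T^3$ terms of conductor $T^{16}$. The following bound is predicted by the Random Wave Conjecture and by the Generalized Lindel\"of Hypothesis.

\begin{conjecture}\label{conj}
Let $\phi$ be an $L^2$-normalized Hecke-Maass cusp form, or a truncated Eisenstein series, of Laplace eigenvalue $1+T^2$ on a fixed congruence quotient of $\mathbb H^3$. Then $\|\phi\|_4\ll T^\epsilon$ as $T\to\infty$.
\end{conjecture}

The analogous statement for $L^p$ is false when $p>6$, because of the large values found by Rudnick and Sarnak \cite{RS}. Sogge's bound \cite{So} is $\|\phi\|_4\ll T^{1/4}$ on compact sets, and curvature saves a power of $\log T$ on closed manifolds \cite{BS}. For Eisenstein series, the sharp sup-norm bound $T^{1/2+\epsilon}$ of \cite{Bl, KKL} again leads to the exponent $\frac14$, and so does the spectral large sieve \cite{Qi}. We prove Conjecture \ref{conj} for the analogues of the two families treated in \cite{DK} and \cite{HK1}.

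Fix an imaginary quadratic field $F$. Let $\Gamma$ be a congruence subgroup of $\mathrm{SL}_2(\mathcal O_F)$, and let $E(\bz,s)$ be the Eisenstein series attached to any cusp of $\Gamma\backslash\mathbb H^3$. Its critical line is $\Re(s)=1$. For fixed large $A$, let $E_A$ be the function obtained by removing the constant term above height $A$ in every cusp.

\begin{thm}\label{thm:eis}
For $T\ge 1$ and every $\epsilon>0$, we have
\[
\|E_A(\cdot,1+iT)\|_4\ll_{\Gamma,A,\epsilon} T^\epsilon .
\]
\end{thm}

Now let $\mathrm B$ be a quaternion algebra over $F$, and let $U$ be an open compact subgroup of its finite ideles. The space $\cY=\mathrm B^\times\A^\times\backslash \mathrm B_\A^\times/\mathrm U(2)U$ is a finite union of congruence quotients of $\mathbb H^3$, and it is compact unless $\mathrm B$ is split. A Hecke-Maass form on $\cY$ is \emph{dihedral} if its transfer to $\mathrm{GL}_2$ is cuspidal and induced from a Hecke character of a quadratic extension of $F$. For suitable $U$, such forms exist with arbitrarily large $T$.

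\begin{thm}\label{thm:dih}
Let $\phi$ be an $L^2$-normalized dihedral Hecke-Maass form on $\cY$ of eigenvalue $1+T^2$, where $T\ge1$. Then
\[
\|\phi\|_4\ll_{\cY,\epsilon}T^\epsilon .
\]
\end{thm}

Both theorems rest on a Lindel\"of-on-average bound in which the family and the twist grow together.

\begin{thm}\label{thm:mom}
Let $u_j$ run over the Hecke-Maass newforms over $F$ of a fixed level and trivial central character, with eigenvalues $1+t_j^2$. For fixed $C\ge1$, and for $T$ and $\phi$ as in Theorems \ref{thm:eis} and \ref{thm:dih} respectively, we have
\[
\sum_{|t_j|\le CT}|L(\half+iT,u_j)|^4\ll T^{3+\epsilon},\qquad 
\sum_{|t_j|\le CT}|L(\half,\phi\times u_j)|^2\ll T^{3+\epsilon}.
\]
\end{thm}

The proof also gives equidistribution in almost all balls down to the Planck scale. This should be compared with \cite{H,HK1} for surfaces, and with \cite{CFR} for balls with a fixed centre in dimension three.

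\begin{cor}\label{cor}
Let $\phi$ be as in Theorem \ref{thm:dih}, and let $\mathfrak m(\bz)$ be the mean of $|\phi|^2$ over the component of $\cY$ containing $\bz$. For $0<r\le1$, we have
\[
\int_{\cY}\Big|\frac{1}{\mathrm{vol}(B_r)}\int_{B_r(\bz)}|\phi|^2-\mathfrak m(\bz)\Big|^2d\bz\ll T^\epsilon (rT)^{-1/2}.
\]
\end{cor}

All of these results are unconditional. We do not obtain an asymptotic formula for the fourth moment, and the method does not apply to cusp forms that are not dihedral.

\section{Discussion of the proof}

This section is only a sketch, and it ignores factors of $T^\epsilon$. Let $\pi$ be Eisenstein or dihedral with parameter $T$. Then $\pi\boxtimes\tilde\pi=1\boxplus\eta\boxplus\pi'$, where $\eta^2=1$ and $\pi'$ is of the same kind as $\pi$, with parameter $2T$. By Parseval's identity and the triple product formula, the fourth moment is roughly
\[
1+T^{-2}\sum_{t_j\le 2T}t_j^{-1}L(\half,u_j)L(\half,u_j\otimes\eta)L(\half,\pi'\times u_j).
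\]
It is therefore enough to bound
\[
M_0(T)=\sum_{t_j\ll T} L(\half,u_j)^4\qquad\text{and}\qquad M_\pi=\sum_{t_j\ll T}|L(\half,\pi\times u_j)|^2
\]
by $T^3$.

Representations of $\mathrm{PGL}_2(\C)$ have a parameter $\nu=p+it$ with $p\in\mathbb Z$, and the $u_j$ occupy only the axis $p=0$. We enlarge the family to $|\nu|\le T$, $|\Im(\nu^2)|\le PT$, which is a neighbourhood of both axes. Every representation in this family has a vector that is nearly invariant under a neighbourhood of the identity of size $1/P$ along $\mathrm{SL}_2(\R)$ and size $1/T$ transverse to it. We insert vectors of this shape into the identity
\begin{equation}\label{cross}
\|\varphi_1\varphi_2\|_2^2=\langle|\varphi_1|^2,|\varphi_2|^2\rangle
\end{equation}
and expand both sides spectrally.

When $\varphi_1$ and $\varphi_2$ are Eisenstein series at the central point, the result is essentially
\[
\frac{M_0(T)}{T^3}\ll P+\frac1P\cdot\frac{M_0(T/P)}{(T/P)^3}.
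\]
For $P=1$ this says nothing, which reflects the criticality of the problem. For larger $P$ there is a gain of $1/P$, and iteration gives $M_0(T)\ll T^3$.

When $\varphi_1\in\pi$, we use a different gain. The dual side now carries only the square root of $L(\half,\pi'\times u_j)$, so H\"older's inequality gives
\[
M_\pi\ll T^3+M_0(T)^{3/4}M_{\pi'}^{1/4}.
\]
Our class of representations is closed under $\pi\mapsto\pi'$. Hence any bound $T^{3+\theta}$ for the whole class improves itself to $T^{3+\theta/4}$. We never need asymptotics of special functions: the upper bounds for the dual weights all come from one integration by parts in a complex Euler integral.

Reciprocity for the fourth moment goes back to Kuznetsov and Motohashi \cite{Mo}, and it underlies the hybrid bounds of Jutila and Motohashi \cite{JM} over $\mathbb Q$. The use of \eqref{cross} with well chosen vectors is due to Bernstein and Reznikov \cite{BR} and to Michel and Venkatesh \cite{MV}, whose treatment of the regularization we follow. Our vectors are an anisotropic variant of the analytic newvectors of \cite{JN,BJN}. Humphries and Khan \cite{HK2} combined reciprocity with H\"older's inequality to bound $L^4$-norms on surfaces. Qi \cite{Qi} suggested that reciprocity might be needed for the spherical family over $\mathbb Q(i)$. Enlarging a family and iterating is familiar from Heath-Brown's quadratic large sieve \cite{HB}.

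\section{Notation and preliminaries}

Let $\A$ be the adele ring of $F$ and $|\cdot|_\A$ the idelic norm. On $\C$ we use the usual absolute value, so that $|y|_\A=|y|^2$ at infinity. We write $dy$ for Lebesgue measure and $d^\times y=dy/|y|^2$. Put
\[
n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad \bar n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]

We work throughout at \emph{bounded level}. This means that an ideal $\mathfrak n$ is fixed, that all conductors divide $\mathfrak n$, and that all vectors are invariant under the principal congruence subgroup of level $\mathfrak n$. Every statement is asserted for every $\mathfrak n$, so a proof may enlarge $\mathfrak n$ finitely many times. Implied constants may depend on $F$, $\mathfrak n$ and $\epsilon$, and the value of $\epsilon$ may change from line to line. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$.

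Let $S$ consist of the infinite place and the primes dividing $\mathfrak n$ or the different. From now on all $L$-functions are taken without their Euler factors at $S$. By the bound $7/64$ towards the Ramanujan conjecture \cite{BB}, the finite factors omitted are $\asymp1$ at the points we use.

\subsection{The complex place}
For $\nu=p+it$ with $p\in\mathbb Z$ and $t\in\R$, put
\[
\chi_\nu(y)=(y/|y|)^p|y|^{it}=y^{\nu/2}\,\bar y^{-\bar\nu/2}.
\]
We call such $\nu$ tempered. For real $\nu$ with $0<|\nu|\le\frac7{32}$ we put $\chi_\nu=|\cdot|^\nu$ and call $\nu$ exceptional. Let $I(\nu)$ be the space of smooth functions on $\mathrm{PGL}_2(\C)$ satisfying $f(n(z)a(y)g)=|y|\chi_\nu(y)f(g)$. The \emph{line function} of $f$ is $f[z]=f(wn(z))$. For tempered $\nu$, the invariant norm is the $L^2(\C)$-norm of the line function.

After a fixed rescaling of the Whittaker models, the additive character at infinity is $\psi(z)=e^{i\Im(z)}$. Put $\hat f(y)=\int f[z]\psi(-yz)\,dz$, and abbreviate $W(a(y))$ to $W(y)$. For real $\alpha$, the Whittaker function of $f\in I(i\alpha)$ is
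\begin{equation}\label{whit}
W(y)=|y|^{1-i\alpha}\hat f(y).
\end{equation}
Whittaker models are normed by $\int|W(y)|^2d^\times y$, and $\cS_d$ denotes the Sobolev norm of order $d$. By \cite[Proposition 3.2.3]{MV} there is an absolute $d$ such that, uniformly in $\nu$,
\begin{equation}\label{whitbound}
W(y)\ll\cS_d(W)\min(|y|^{3/4},|y|^{-1}).
\end{equation}

\subsection{Automorphic representations}
We normalize automorphic forms by their Whittaker functions. Outside $S$ these are spherical with value $1$ at the identity, and the \emph{Whittaker norm} of a form is the norm of its Whittaker function at $S$. For a cusp form in $\pi$, the Petersson norm is $\asymp L(1,\mathrm{ad}\,\pi)^{1/2}$ times the Whittaker norm. If $\pi=\mu_1\boxplus\mu_2$ with unitary $\mu_i$, and $f_s$ is the flat section through a vector $f$ of the induced model, we put
\[
\varphi(s)=L(1+2s,\mu_1/\mu_2)E(f_s).
\]
This is holomorphic for $|\Re(s)|<\frac12$, and $\varphi=\varphi(0)$ has Whittaker norm $\asymp\|f\|$. For a cusp form $\varphi$ we put $\varphi(s)=\varphi$.

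The letter $\sigma$ denotes a cuspidal representation of $\mathrm{PGL}_2(\A)$ or a unitary Eisenstein representation $\mu\boxplus\mu^{-1}$, and we write $\sigma_\infty=I(\nu)$. At bounded level, $\nu$ is exceptional for only finitely many $\sigma$. Let $d\sigma$ be the measure in the spectral decomposition, and put $d^*\sigma=d\sigma/L^*(\sigma)$, where $L^*(\sigma)$ is $L(1,\mathrm{ad}\,\sigma)$ or $|L(1,\mu^2)|^2$ respectively. For a function $\Phi$ on $\mathrm{PGL}_2(F)\backslash\mathrm{PGL}_2(\A)$, let $\Pi_\sigma\Phi\in\sigma$ be its spectral component. By Weyl's law, the convexity bound and the standard polynomial lower bound for $L^*(\sigma)$, all the mean values below are bounded by a fixed power of their parameters.

For $\alpha\ge1$, let $\cD(\alpha)$ be the set of representations $\pi$ of $\mathrm{GL}_2(\A)$ with $\pi_\infty=I(i\alpha)$ that are either cuspidal dihedral or of the form $\mu_1\boxplus\mu_2$ with unitary $\mu_i$. Such a $\pi$ is induced from a character $\kappa$ of a quadratic \'etale algebra over $F$. Let $\kappa^c$ be the Galois conjugate of $\kappa$, let $\eta$ be the character attached to the algebra, and let $\pi'$ be induced from $\kappa/\kappa^c$. Then $\pi'\in\cD(2\alpha)$, its central character $\eta$ satisfies $\eta^2=1$, and
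\begin{equation}\label{factor}
L(s,\pi\times\tilde\pi\times\sigma)=L(s,\sigma)L(s,\sigma\otimes\eta)L(s,\pi'\times\sigma).
\end{equation}
Twisting by $\eta$ preserves $\nu$ and $d^*\sigma$.

\subsection{Triple products}
For $v,v'\in I(i\alpha)$, define $\ell_\nu(v,v')\in I(\nu)$ by
\begin{equation}\label{ell}
\ell_\nu(v,v')(g)=\int_{\C^\times}W_v(a(y)g)\overline{W_{v'}(a(y)g)}\,\chi_\nu^{-1}(y)\,|y|^{-1}d^\times y .
\end{equation}
This map is equivariant. Write $\ell_\nu(v)=\ell_\nu(v,v)$, and put
\[
h_\nu(v)=\|\ell_\nu(v)\|^2\quad(\nu\text{ tempered}),\qquad h_\nu(v)=\int\ell_\nu(v)[z]\,\ell_{-\nu}(v)[z]\,dz\quad(\nu\text{ exceptional}).
\]
By \cite[Lemma 3.4.2]{MV}, the integral of a product of three matrix coefficients is a constant times the absolute square of the local Rankin-Selberg integral, whichever of the three principal series is taken in its induced model. The bilinear form of this identity is holomorphic in the inducing parameters, so it remains valid for exceptional $\nu$. Summing over an orthonormal basis $\{e\}$ of $I(\nu)$ gives
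\begin{equation}\label{matrix}
h_\nu(v)=c\sum_e\int_{\mathrm{PGL}_2(\C)}|\langle gv,v\rangle|^2\langle ge,e\rangle\,dg
\end{equation}
with an absolute constant $c>0$.

\begin{lem}\label{lem:triple}
Let $\pi\in\cD(\alpha)$, or let $\pi=1\boxplus\omega$ with $\omega^2=1$. Let $\varphi\in\pi$ be the tensor product of $v\in\pi_\infty$ with a vector of Whittaker norm $O(1)$ at the finite places. Then
\[
\|\Pi_\sigma|\varphi|^2\|^2\ll\frac{|L(\half,\pi\times\tilde\pi\times\sigma)|}{L^*(\sigma)}\,h_\nu(v).
\]
If $\nu$ is tempered, then $\Pi_\sigma|\varphi|^2=\ell_\nu(v)\otimes u$, where $u$ lies in the finite part of $\sigma$ and $\|u\|^2\ll|L(\half,\pi\times\tilde\pi\times\sigma)|/L^*(\sigma)$.
\end{lem}

\begin{proof}
If $\pi$ and $\sigma$ are cuspidal, we apply Ichino's formula \cite{Ic}. The factors $L(1,\mathrm{ad}\,\pi)$ in it cancel against our normalization. Otherwise we apply the Rankin-Selberg formula \eqref{unfold} below. In both cases the factor at infinity is \eqref{matrix}. At the finite places of $S$, the local integrals are uniformly bounded, because the level is bounded, $\pi$ is tempered and $\sigma$ satisfies the bound $7/64$. The last assertion follows from the uniqueness of invariant trilinear forms for $\mathrm{GL}_2(\C)$ \cite{Lo}.
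\end{proof}

\subsection{Regularization}\label{sec:reg}
We recall the properties of Zagier's regularized integral \cite{Za}, in the adelic form of \cite[Sections 4.3--4.4]{MV}. The \emph{exponents} of a product of automorphic forms are the characters by which the terms of the product of their constant terms transform under $a(y)$. Call the product \emph{admissible} if no exponent agrees with $|y|_\A$ at infinity. The regularized integral is defined on admissible products, is invariant, and extends the ordinary integral. It vanishes on an admissible Eisenstein series and on an admissible product of two Eisenstein series.

If $f$ is induced from the quasi-characters $(\mu_1,\mu_2)$, and $\varphi_a\in\pi_a$ and $\varphi_b\in\pi_b$ have Whittaker functions $W_a,W_b$ for opposite additive characters, then
\begin{equation}\label{unfold}
\reg E(f)\varphi_a\varphi_b=c_S\,\frac{L(\half,\mu_1\times\pi_a\times\pi_b)}{L(1,\mu_1/\mu_2)}\int_{N(F_S)\backslash\mathrm{PGL}_2(F_S)}fW_aW_b ,
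\end{equation}
in the sense of meromorphic continuation. The projections $\Pi_\sigma$ are defined by regularized integrals when necessary.

Suppose that each of $\varphi_a,\varphi_b$ is a cusp form or a unitary Eisenstein series, and that $\varphi_a\varphi_b$ is admissible and invariant under the centre. If both are Eisenstein series, with constant terms $f_a^++f_a^-$ and $f_b^++f_b^-$, put
\[
\cE(\varphi_a,\varphi_b)=\sum_{\pm,\pm}E(f_a^\pm f_b^\pm).
\]
Otherwise put $\cE(\varphi_a,\varphi_b)=0$. The facts above give the following.

\begin{itemize}
\item[(R1)] The function $\varphi_a\varphi_b-\cE(\varphi_a,\varphi_b)$ is square-integrable and has the same projections $\Pi_\sigma$ as $\varphi_a\varphi_b$. Unless both forms are cuspidal, it is orthogonal to the one-dimensional spectrum.
\item[(R2)] Suppose that the parameters of two forms $\varphi_a,\varphi_b$ with inverse central characters, and each of their Sobolev norms, are polynomially bounded in $T$. Then $(\Pi_\sigma(\varphi_a(s)\varphi_b(s')))_\sigma$ is holomorphic for $|s|,|s'|\le\frac1{10}$, with values in $\int^\oplus\sigma\,d\sigma$ and norm $T^{O(1)}$.
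\end{itemize}
For (R2), note that each spectral coefficient is given by \eqref{unfold}, unless both forms are cuspidal, in which case there is nothing to prove. In the stated range the local integrals converge and the $L$-function has no pole. The coefficient is bounded by a fixed power of the conductors and Sobolev norms involved. Moving powers of the Laplacian of $\mathrm{PGL}_2(\C)$ onto $\varphi_a(s)\varphi_b(s')$ then makes the spectral sum converge uniformly.

We will remove the admissibility condition by means of the next lemma.

\begin{lem}\label{lem:diff}
Let $H(s)$ be holomorphic for $|s|\le\frac1{100}$, with values in a Hilbert space and norm $T^{O(1)}$. Suppose that $\|H(s)\|\ll T^\epsilon|s|^{-O(1)}$ for imaginary $s\ne0$. Then $\|H(0)\|\ll T^\epsilon$.
\end{lem}

\begin{proof}
By Cauchy's estimate, $\sum_{j=0}^k(-1)^j\binom kjH(ijT^{-\epsilon})$ has norm $\ll_kT^{O(1)-k\epsilon}$. Take $k$ large and apply the hypothesis to the terms with $j\geq1$.
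\end{proof}

\section{A mean value version}

For $T,P\ge1$ and $\pi\in\cD(\alpha)$, define
\begin{gather*}
\cF(T,P)=\{\sigma:\ |\nu|\le T,\ |\Im(\nu^2)|\le PT\},\\
M_0(T,P)=\int_{\cF(T,P)}|L(\half,\sigma)|^4d^*\sigma,\qquad M_\pi(P)=\int_{\cF(\alpha P,P)}|L(\half,\pi\times\sigma)|^2d^*\sigma .
\end{gather*}
Every spherical $\sigma$ with $|\nu|\le T$ belongs to $\cF(T,1)$.

\begin{prop}\label{the-prop}
\textup{(i)} We have $M_0(T,P)\ll PT^{3+\epsilon}$.

\textup{(ii)} If the central character $\omega$ of $\pi\in\cD(\alpha)$ satisfies $\omega^2=1$, then $M_\pi(P)\ll P^5\alpha^{3+\epsilon}$.
\end{prop}

The proof of the proposition occupies Sections \ref{sec:spec}--\ref{sec:concl}. We first check that it is all we need.

\begin{lem}
Proposition \ref{the-prop} implies Theorems \ref{thm:eis}, \ref{thm:dih}, \ref{thm:mom} and Corollary \ref{cor}.
\end{lem}

\begin{proof}
Theorem \ref{thm:mom} follows from (ii) and the standard bound $L(1,\mathrm{ad}\,\sigma)\ll T^\epsilon$. For its first part we take $\pi=|\cdot|_\A^{iT}\boxplus|\cdot|_\A^{-iT}$.

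Let $\pi\in\cD(T)$, and let $\varphi\in\pi$ be spherical at infinity and of Whittaker norm $O(1)$. Only spherical $\sigma$, with $\nu=it$, occur in $|\varphi|^2$. The spherical function is $\sin(tr)/(t\sinh r)$, so \eqref{matrix} is a constant multiple of
\[
\int_0^\infty\frac{\sin^2(Tr)\sin(tr)}{T^2t\sinh r}\,dr=\frac{\pi}{8T^2t}\Big(2\tanh\frac{\pi t}2-\sum_\pm\tanh\frac{\pi(t\pm2T)}2\Big)\ll\frac{e^{-\pi\max(0,|t|-2T)}}{T^2(1+|t|)}.
\]
By Lemma \ref{lem:triple}, \eqref{factor} and H\"older's inequality, we have for $1\le K\le4T$ that
\begin{equation}\label{dyadic}
\int_{K\le1+|\nu|<2K}\|\Pi_\sigma|\varphi|^2\|^2d\sigma\ll\frac{M_0(2K,1)^{1/2}M_{\pi'}(4)^{1/2}}{T^2K}\ll T^\epsilon\Big(\frac KT\Big)^{1/2}.
\end{equation}
The range $1+|\nu|>4T$ is negligible.

Ichino's formula holds for every quaternion algebra. Moreover, for dihedral $\pi$ we have $L(1,\mathrm{ad}\,\pi)=L(1,\eta)L(1,\pi')\gg T^{-\epsilon}$, by the classical lower bound for Hecke $L$-functions. Hence \eqref{dyadic} also holds for the form $\phi$ of Theorem \ref{thm:dih}. The projection of $|\phi|^2$ to the one-dimensional spectrum is $\mathfrak m$, which is bounded. Summing over dyadic $K$ proves Theorem \ref{thm:dih}. Averaging over $B_r$ multiplies the component with parameter $t$ by $O(\min(1,|rt|^{-1}))$, so Corollary \ref{cor} follows as well.

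It remains to prove Theorem \ref{thm:eis}. The series $E(\cdot,1+iT)$ is the restriction of a sum of $O(1)$ adelic series $E(f)$, each in some $\pi\in\cD(T)$, with $f$ spherical at infinity and $\|f\|\ll1$. Since $L(1,\mu_1/\mu_2)\gg T^{-\epsilon}$, it suffices to bound $\|\varphi_A\|_4$ for $\varphi$ as above, where the subscript denotes truncation. Put $\varphi'=\overline{\varphi(\bar s)}$. Let $R(s)$ be the square-integrable function with components $\Pi_\sigma(\varphi\varphi')$, and let
\[
H(s)=\varphi_A\varphi'_A-R(s).
\]
By (R2) and the Fourier expansion, $H$ is holomorphic and has norm $T^{O(1)}$. By \eqref{dyadic} we have $\|R(0)\|_2\ll T^\epsilon$. So we only need to verify the remaining hypothesis of Lemma \ref{lem:diff}.

Let $s\ne0$ be imaginary, and let $e,e'$ be the constant terms of $\varphi,\varphi'$. Write $\mathbf 1_A$ for the indicator function of the region above height $A$, and $\mathcal M$ for the intertwining operator. By (R1),
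\[
H(s)=\sum_{f_*}\big(E_A(f_*)+\mathbf 1_A\mathcal Mf_*\big)-\mathbf 1_A\,(e\varphi'_A+e'\varphi_A),
\]
where $f_*$ runs over the four terms of $ee'$. Each $f_*$ has norm $O(T^\epsilon)$. It is induced from $\mu|\cdot|_\A^{1/2}$, where $\mu_\infty=|\cdot|^{i\beta}$ with $|s|\ll|\beta|\ll T$. The local intertwining integrals converge absolutely there, so
\[
\|\mathcal Mf_*\|\ll|L(1,\mu^2)|\,\|f_*\|\ll T^\epsilon|s|^{-1}.
\]
The Maass-Selberg relation now gives
\[
\|E_A(f_*)\|_2^2\ll\|f_*\|^2+\|\mathcal Mf_*\|^2+|\beta|^{-1}\|f_*\|\|\mathcal Mf_*\|\ll T^\epsilon|s|^{-2},
\]
and the bounded function $\mathbf 1_A\mathcal Mf_*$ satisfies the same estimate.

Finally, $e,e'\ll T^\epsilon y$ at height $y$, and the volume element is $dz\,dy/y^3$. Parseval's identity in $z$ gives
\[
\|\mathbf 1_Ae'\varphi_A\|_2^2\ll T^\epsilon\sum_{n\ne0}|n|^{-2+\epsilon}\int_A^\infty|W(ny)|^2\frac{dy}y\ll T^\epsilon .
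\]
Here $n$ runs over a fixed lattice in $\C$. The integral is $O(1)$, and it decays rapidly once $|n|>T^2$. The term $e\varphi_A'$ is treated in the same way. Hence $\|H(s)\|_2\ll T^\epsilon|s|^{-1}$, as required.
\end{proof}

\section{Spectral decomposition of the mixed moment}\label{sec:spec}

From now on $T$ is large, $1\le P\le T$, and
\[
X=T/P.
\]
We let $\pi_1$ be either $1\boxplus1$, in which case we put $\alpha=0$, or an element of $\cD(\alpha)$ with $\alpha\le T$. We assume that its central character $\omega$ satisfies $\omega^2=1$, and we put $\pi_2=1\boxplus\omega$. The precise form of \eqref{cross} is as follows.

\begin{prop}\label{prop:cross}
For $j=1,2$, let $\varphi_j\in\pi_j$ have Whittaker norm $O(1)$ and Sobolev norms polynomially bounded in $T$. Then
\[
\int\|\Pi_\sigma(\varphi_1\varphi_2)\|^2d\sigma=\int\big\langle\Pi_\sigma|\varphi_1|^2,\Pi_\sigma|\varphi_2|^2\big\rangle\,d\sigma+O(T^\epsilon).
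\]
\end{prop}

\begin{proof}
For $|s|\le\frac1{100}$, put
\[
\phi_1=\varphi_1(s),\qquad\phi_2=\varphi_2(2s),\qquad\phi_3=\overline{\varphi_1(4\bar s)},\qquad\phi_4=\overline{\varphi_2(8\bar s)},
\]
and
\[
\cG_{ij,kl}(s)=\int\big\langle\Pi_\sigma(\phi_i\phi_j),\Pi_\sigma(\overline{\phi_k\phi_l})\big\rangle\,d\sigma .
\]
By (R2), the function $H=\cG_{12,34}-\cG_{13,24}$ is holomorphic and of size $T^{O(1)}$. We must show that $H(0)\ll T^\epsilon$.

Let $s\ne0$ be imaginary. In the products below, every exponent of real part $1$ has the form $|y|_\A|y|^{ia\alpha+2bs}$ at infinity. Here $a\in\mathbb Z$, and $b$ is a nonempty signed sum of distinct elements of $\{1,2,4,8\}$. Since $0<|2bs|\le\frac3{10}$, and $\alpha=0$ or $\alpha\ge1$, all these products are admissible. By (R1) and Parseval's identity,
\begin{align*}
\cG_{ij,kl}&=\int\big(\phi_i\phi_j-\cE(\phi_i,\phi_j)\big)\big(\phi_k\phi_l-\cE(\phi_k,\phi_l)\big)\\
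&=\reg\phi_1\phi_2\phi_3\phi_4-\reg\cE(\phi_i,\phi_j)\phi_k\phi_l-\reg\cE(\phi_k,\phi_l)\phi_i\phi_j .
\end{align*}
The one-dimensional spectrum does not contribute, because $\phi_2$ is an Eisenstein series. The first term in the last line cancels in $H$. Thus $H(s)$ is a signed sum of at most $16$ terms $\reg E(f_i^\pm f_j^\pm)\phi_k\phi_l$. By \eqref{unfold}, each of these is a constant times
\[
\frac{L(1,\mu\times\phi_k\times\phi_l)}{L(2,\mu^2)}\int_{\mathbf K_S}f_i^\pm f_j^\pm(g)\int_{F_S^\times}W_kW_l(a(y)g)\,\mu(y)\,d^\times y\,dg,
\]
where $\mu$ is unitary and $\mathbf K_S$ is the maximal compact subgroup.

The inner integral is $O(1)$ by Cauchy-Schwarz. The global intertwining operator is unitary, so $\|f_i^-\|=\|f_i^+\|\ll T^\epsilon|s|^{-1}$, and the outer integral is $\ll T^\epsilon|s|^{-2}$. The numerator is a product of at most four Hecke $L$-functions. They have conductor $T^{O(1)}$ and are evaluated on the $1$-line, at distance $\gg|s|$ from any pole. Hence $H(s)\ll T^\epsilon|s|^{-6}$, and Lemma \ref{lem:diff} completes the proof.
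\end{proof}

\section{The choice of vectors}

Fix $\delta>0$, small in terms of $\epsilon$. Factors $T^{O(\delta)}$ will be absorbed into $T^\epsilon$. Fix also a nonzero smooth function $b\ge0$ supported on $[-1,1]$. Let $v_1\in I(i\alpha)$ be the vector with Whittaker function
\[
W(y_1+iy_2)=X^{1/2}\,b(2y_1/T-3)\,b(y_2/P),
\]
which is supported on the box $\cB=[T,2T]\times[-P,P]$. Let $v_2\in I(0)$ be the vector with
\[
v_2(\bar n(z))=f_2(z):=T^\delta(PT)^{1/2}\,b(PT^\delta x_1)\,b(T^{1+\delta}x_2),\qquad z=x_1+ix_2 .
\]
Both vectors have norm $\asymp1$.

At a finite place $\mathfrak p\in S$ we take the vector of $\pi_{1,\mathfrak p}$ whose Whittaker function restricts to the indicator of $\mathcal O_{\mathfrak p}^\times$. In any generic representation, this vector is a combination of at most three fixed translates of the newvector. It is therefore invariant under a principal congruence subgroup of level $\mathfrak p^k$, where $k$ depends only on $\mathfrak n$. In $\pi_{2,\mathfrak p}$ we take the induced vector whose restriction to $\bar n(F_{\mathfrak p})$ is the indicator of $\bar n(\mathfrak p^k)$. This defines $\varphi_1\in\pi_1$ and $\varphi_2\in\pi_2$. They satisfy the hypotheses of Proposition \ref{prop:cross}; for $v_1$, this is checked in the next proof.

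\begin{lem}\label{lem:lower}
For $\sigma\in\cF(T,P)$ we have
\[
\|\Pi_\sigma(\varphi_1\varphi_2)\|^2\gg\frac{1}{PT^{3+\epsilon}}\,\frac{|L(\half,\pi_1\times\sigma)|^2}{L^*(\sigma)}.
\]
\end{lem}

\begin{proof}
We first describe the action of $\bar n(z)$ on the functions $W(y)$ in $I(\nu)$. The holomorphic derivatives of $n(z)$ and $a(y)$ act as $\mathsf E=y/2$ and $\mathsf D=y\partial_y$. Let $\mathsf F$ be the holomorphic derivative of $\bar n(z)$. The Casimir element $\mathsf D^2-\mathsf D+\mathsf E\mathsf F$ acts by $(\nu^2-1)/4$. This relation and its antiholomorphic counterpart give
\[
\mathsf F=\frac{\nu^2-1}{2y}-2y\partial_y^2,\qquad\bar{\mathsf F}=-\frac{\bar\nu^2-1}{2\bar y}+2\bar y\partial_{\bar y}^2 .
\]
Write $\partial_j=\partial/\partial y_j$. Then $\bar n(x_1+ix_2)=\exp(x_1Z_1+x_2Z_2)$, where
\begin{align*}
Z_1&=\mathsf F+\bar{\mathsf F}=i\Big(\Im\frac{\nu^2-1}y-y_2(\partial_1^2-\partial_2^2)+2y_1\partial_1\partial_2\Big),\\
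Z_2&=i(\mathsf F-\bar{\mathsf F})=i\Big(\Re\frac{\nu^2-1}y-y_1(\partial_1^2-\partial_2^2)-2y_2\partial_1\partial_2\Big).
\end{align*}

Let $\cW$ be the class of smooth functions supported on $\cB$ whose derivatives $\partial_1^j\partial_2^k$ are $O_{j,k}(X^{1/2}T^{-j}P^{-k})$. The definition of $\cF(T,P)$ ensures that on $\cB$,
\[
\Im\frac{\nu^2-1}y=\frac{y_1\Im(\nu^2)-y_2\Re(\nu^2-1)}{y_1^2+y_2^2}\ll P,
\]
and that the derivatives $\partial_1^j\partial_2^k$ of this function are $\ll PT^{-j}P^{-k}$. It follows that $Z_1\cW\subset P\cW$ and $Z_2\cW\subset T\cW$. The Lie algebra of the upper triangular group also maps $\cW$ into $T\cW$, so $\cS_d\ll T^d$ on $\cW$.

For $z$ in the support of $f_2$, the operator $x_1Z_1+x_2Z_2$ maps $\cW$ into $T^{-\delta}\cW$. Taylor's theorem to a high order then gives
\begin{equation}\label{taylor}
\bar n(z)W=W+W'+W'',\qquad W'\in T^{-\delta}\cW,\qquad\cS_d(W'')\ll T^{-100}.
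\end{equation}
This holds in $\sigma_\infty$. It also holds in $I(i\alpha)$, because $\alpha\le T$.

Let $e\in\sigma$ have the same functions $W(y)$ as $\varphi_1$ at the places of $S$, so that $\|e\|^2\asymp L^*(\sigma)$. By \eqref{unfold}, $\langle\varphi_1\varphi_2,e\rangle$ is a constant times $L(\half,\pi_1\times\sigma)$ times the local integrals at $S$. At the finite places these are positive constants. At infinity, \eqref{taylor} and \eqref{whitbound} show that the local integral is
\begin{multline*}
\int f_2(z)\int(\pi_1(\bar n(z))W)(y)\,\overline{(\sigma(\bar n(z))W)(y)}\,\frac{d^\times y}{|y|}\,dz\\
=(1+O(T^{-\delta}))\int f_2(z)\,dz\int|W(y)|^2\frac{d^\times y}{|y|}\asymp T^{-\delta}(PT)^{-1/2}T^{-1}.
\end{multline*}
The lemma follows from $\|\Pi_\sigma(\varphi_1\varphi_2)\|\ge|\langle\varphi_1\varphi_2,e\rangle|/\|e\|$.
\end{proof}

\section{An Euler integral}

For distinct $\xi_1,\xi_2\in\C^\times$, define
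\[
J(\xi_1,\xi_2)=\int_\C\chi_\nu\Big(\frac{(\tau-\xi_1)(\tau-\xi_2)}{\tau}\Big)\Big|\frac{\tau-\xi_2}{\tau-\xi_1}\Big|^{2i\alpha}\frac{d\tau}{|\tau(\tau-\xi_1)(\tau-\xi_2)|}.
\]
The integral converges absolutely. Put
\[
\Xi=\max(|\xi_1|,|\xi_2|),\qquad m=\frac{\min(|\xi_1|,|\xi_2|,|\xi_1-\xi_2|)}{\Xi},\qquad D=\nu^2\xi_1\xi_2-\alpha^2(\xi_1-\xi_2)^2 .
\]

\begin{lem}\label{lem:J}
For tempered $\nu$ we have
\begin{align}
J&\ll\Xi^{-1}\log(2/m),\label{J1}\\
J&\ll|D|^{-1/2}\log\big((2+|\nu|+\alpha)/m\big)\qquad(\nu\ne0).\label{J2}
\end{align}
For fixed exceptional $\nu=\pm\rho$ with $\rho>0$, we have
\begin{equation}\label{J3}
J\ll\Xi^{-1\pm\rho}\big(\Xi/|\xi_1-\xi_2|\big)^{2\rho}\log(2/m).
\end{equation}
\end{lem}

\begin{proof}
By homogeneity we may assume that $\Xi=1$. The bounds \eqref{J1} and \eqref{J3} follow on taking absolute values.

For \eqref{J2}, assume that $D\ne0$. Write the integrand as $\Omega/|r|$, where $r=\tau(\tau-\xi_1)(\tau-\xi_2)$ and $|\Omega|=1$. Then
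\[
\partial_\tau\Omega=\frac q{2r}\,\Omega,\qquad q=\nu(\tau^2-\xi_1\xi_2)-2i\alpha(\xi_1-\xi_2)\tau .
\]
The quadratic $q$ has discriminant $4D$. If $\tau_1,\tau_2$ are its roots, then
\[
\frac1{|q|}\le\frac1{2|D|^{1/2}}\Big(\frac1{|\tau-\tau_1|}+\frac1{|\tau-\tau_2|}\Big).
\]
Let $R=(2+|D|)/m$. Let $V$ be a smooth cutoff that vanishes if $|\tau|\ge2R$ or some $|\tau-\tau_j|\le1/R$, and equals $1$ if $|\tau|\le R$ and both $|\tau-\tau_j|\ge2/R$. We choose it so that $|\nabla V|\ll|\tau|^{-1}+\sum_j|\tau-\tau_j|^{-1}$. The part of $J$ weighted by $1-V$ is $O(1/(Rm))$, which is acceptable.

In the other part we integrate by parts once. The zeros of $r$ give no boundary terms, since $r/|r|$ is bounded. We get
\[
\int\frac{V\Omega}{|r|}\,d\tau=-2\int\Omega\,\partial_\tau\Big(\frac{Vr}{q|r|}\Big)d\tau\ll\sum_{z\in\{0,\xi_1,\xi_2,\tau_1,\tau_2\}}\int_{\mathrm{supp}\,V}\frac{d\tau}{|q|\,|\tau-z|}\ll\frac{\log R}{|D|^{1/2}}.\qedhere
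\]
\end{proof}

The integral $J$ is the kernel of $\ell_\nu$ on the Fourier side.

\begin{lem}\label{lem:kernel}
For $f,f'\in I(i\alpha)$ we have
\begin{equation}\label{kernel}
\ell_\nu(f,f')[z]=\gamma_\nu\iint\chi_\nu\Big(\frac{z_1-z_2}{(z-z_1)(z-z_2)}\Big)\Big|\frac{z-z_1}{z-z_2}\Big|^{2i\alpha}\frac{f[z_1]\overline{f'[z_2]}\,dz_1dz_2}{|z_1-z_2||z-z_1||z-z_2|}.
\end{equation}
If both line functions are Schwartz, then
\begin{equation}\label{fourier}
\widehat{\ell_\nu(f,f')}(\xi)=c_\nu\int\hat f(\xi_2+\xi)\overline{\hat f'(\xi_2)}\,J(\xi_2+\xi,\xi_2)\,d\xi_2 .
\end{equation}
For tempered $\nu$, the numbers $|\gamma_\nu|$ and $|c_\nu|$ are absolute constants. For exceptional $\nu$, so is $|c_\nu c_{-\nu}|$.
\end{lem}

\begin{proof}
For a quasi-character $\chi$ in our range, the Fourier transform of $\chi^{-1}(y)/|y|$ is $\gamma(\chi)\chi(z)/|z|$. By Fourier inversion $|\gamma(\chi)\gamma(\chi^{-1})|=4\pi^2$, and $|\gamma(\chi)|=2\pi$ for unitary $\chi$. By \eqref{whit} and \eqref{ell},
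\[
\ell_\nu(f,f')(g)=\gamma(\chi_\nu)\iint(gf)[u_1]\,\overline{(gf')[u_2]}\,\frac{\chi_\nu(u_1-u_2)}{|u_1-u_2|}\,du_1du_2 .
\]
For $g=wn(z)$ we have $(gf)[u]=|u|^{-2-2i\alpha}f[z-1/u]$. The substitution $z_j=z-1/u_j$ gives \eqref{kernel}.

The kernel of \eqref{kernel} is a product of three functions of the form $\chi(\cdot)/|\cdot|$, evaluated at $z_1-z_2$, $z-z_1$ and $z-z_2$. Write them as Fourier integrals with dual variables $-\tau$, $\xi_1-\tau$ and $\tau-\xi_2$. The integrals over $z_1$ and $z_2$ give $\hat f(\xi_1)\overline{\hat f'(\xi_2)}\psi((\xi_1-\xi_2)z)$, and the integral over $\tau$ gives $J$. Both the initial and the final integrals converge absolutely, so the computation is justified by inserting Gaussian convergence factors. The constant $c_\nu$ is a product of factors $\gamma(\chi)$, which gives the last assertions.
\end{proof}

\section{The dual contribution}

We now estimate the weights on the right hand side of Proposition \ref{prop:cross}. Let $f_1$ be the line function of $v_1$. The translate of $v_2$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ has line function $f_2$, and translation does not change $h_\nu$. For $j=1,2$ we have $\hat f_j\ll(PT)^{-1/2}$, with rapid decay outside the rectangle
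\[
\cR=\{|y_1|\le T^{1+2\delta},\ |y_2|\le PT^{2\delta}\}.
\]
By \eqref{J1} and \eqref{J3}, the region outside $\cR$ contributes negligibly to \eqref{fourier}. Also $h_\nu(v_j)\ll T^{O(1)}$, uniformly in $\nu$.

We will repeatedly use that the integral of $1/|y-y_0|$ over a rectangle with sides $L_1\ge L_2$ is $\ll L_2\log(2L_1/L_2)$. The logarithms in Lemma \ref{lem:J} change such integrals only by powers of $\log T$, and we absorb them into $T^\epsilon$.

\subsection{The support of the weights}

\begin{lem}\label{lem:supp}
For every $k\geq 0$ we have
\[
h_\nu(v_2)\ll_kT^{O(1)}\Big(1+\frac{|\nu|^2}{X^2}+\frac{|\Im(\nu^2)|}X\Big)^{-k},
\]
where the exponent of $T$ does not depend on $k$.
\end{lem}

\begin{proof}
We may assume that $\nu$ is tempered. After a further translation by a diagonal matrix, the line function of $v_2$ is $X^{1/2}b(x_1)b(Xx_2)$. Let $\mathcal V$ be the class of functions supported on $|x_1|\le1$, $|x_2|\le1/X$ whose derivatives $\partial_{x_1}^i\partial_{x_2}^j$ are $O_{i,j}(X^{1/2+j})$. The algebra $\mathfrak h=\mathfrak{sl}_2(\R)$ acts through the vector fields
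\[
\partial_{x_1},\qquad x_1\partial_{x_1}+x_2\partial_{x_2},\qquad(x_1^2-x_2^2)\partial_{x_1}+2x_1x_2\partial_{x_2},
\]
together with multiplication by $1$ and $x_1$. So $\mathfrak h$ preserves $\mathcal V$, while $i\mathfrak h\subset\mathfrak{sl}_2(\C)$ maps $\mathcal V$ into $X\mathcal V$.

The holomorphic and antiholomorphic Casimir elements act on $I(\nu)$ by $(\nu^2-1)/4$ and $(\bar\nu^2-1)/4$. Each of them sends $f\otimes\bar f'$, with $f,f'\in\mathcal V$, to $X^2$ times a bounded sum of tensors of the same kind. Their difference is a sum of products of one element of $\mathfrak h$ with one element of $i\mathfrak h$, so it produces only a factor $X$. On such tensors $\|\ell_\nu\|\ll X^{O(1)}$, by \eqref{fourier} and \eqref{J1}. The lemma follows by applying these operators repeatedly and using the equivariance of $\ell_\nu$.
\end{proof}

\subsection{The size of the weights}

\begin{lem}\label{lem:size}
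For $|\nu|\le T^2$, we have
\begin{equation}\label{size1}
h_\nu(v_1)\ll\frac{T^\epsilon}X,\qquad h_\nu(v_2)\ll\frac{T^\epsilon}{X(1+|\nu|)^2}.
\end{equation}
If moreover $\alpha\ge1$ and $|\nu|\ge1$, then
\begin{equation}\label{size2}
h_\nu(v_1)\ll\frac{T^\epsilon}{X\alpha|\nu|}.
\end{equation}
\end{lem}

\begin{proof}
Let $\nu$ be tempered. Up to logarithms, \eqref{J1} gives $J\ll|\xi_1\xi_2|^{-1/2}$. By Cauchy-Schwarz, \eqref{fourier} is then bounded, up to logarithms, by
\[
\int_\cR|\hat f_j(y)|^2\frac{dy}{|y|}\ll T^{-1+\epsilon}.
\]
It is negligible outside $2\cR$, which has area $\ll PT^{1+\epsilon}$. By Plancherel, $h_\nu(v_j)\ll T^\epsilon/X$. For $v_2$ the parameter $\alpha$ in $J$ is zero, so \eqref{J2} saves a further factor $1+|\nu|$ in $J$. This proves \eqref{size1} for tempered $\nu$.

If $\nu=\pm\rho$ is exceptional, we use \eqref{J3} instead. This multiplies the bound for \eqref{fourier} by $T^{\pm\rho+\epsilon}(T/|\xi|)^{2\rho}$. Since $4\rho\le\frac78<1$, the integral of $(T/|\xi|)^{4\rho}$ over $2\cR$ is still $\ll PT^{1+\epsilon}$. Thus the line function of $\ell_{\pm\rho}(v_j)$ has $L^2$-norm $\ll|c_{\pm\rho}|T^{\pm\rho+\epsilon}X^{-1/2}$. Multiplying the two bounds gives \eqref{size1}.

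For \eqref{size2}, Plancherel and Cauchy-Schwarz give
\[
h_\nu(v_1)\ll\sup_{\xi_2\in\cB}\int_\cB|J(\xi_1,\xi_2)|^2d\xi_1 .
\]
Fix $\xi_2$ and put $\lambda(\xi_1)=(\xi_1-\xi_2)/\sqrt{\xi_1\xi_2}$, so that $D=\xi_1\xi_2(\nu+\alpha\lambda)(\nu-\alpha\lambda)$. Points of $\cB$ have argument at most $\pi/4$ in absolute value. Hence, for $\xi,\xi'\in\cB$,
\[
|\lambda(\xi)-\lambda(\xi')|=\frac{|\sqrt\xi-\sqrt{\xi'}|\,|\sqrt{\xi\xi'}+\xi_2|}{|\xi\xi'\xi_2|^{1/2}}\asymp\frac{|\xi-\xi'|}T .
\]
Let $\xi_\pm\in\cB$ minimize $|\nu\pm\alpha\lambda|$. Then $|\nu\pm\alpha\lambda(\xi_1)|\gg\alpha|\xi_1-\xi_\pm|/T$. Since one of $|\nu\pm\alpha\lambda|$ is at least $|\nu|$, we obtain
\[
\frac1{|D|}\ll\frac1{T\alpha|\nu|}\sum_\pm\frac1{|\xi_1-\xi_\pm|}.
\]
Inserting this into \eqref{J2} and integrating over $\cB$ gives $h_\nu(v_1)\ll T^\epsilon P/(T\alpha|\nu|)$, which is \eqref{size2}.
\end{proof}

\subsection{The cross-term}

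When $\alpha=0$ we cannot afford to separate $v_1$ and $v_2$ by Cauchy-Schwarz. We use instead that they are concentrated near different points of $\mathbb P^1(\C)$.

\begin{lem}\label{lem:crossterm}
Suppose that $\alpha=0$ and $P\ge T^\delta$. For tempered $\nu$ with $|\nu|\le T^2$, we have
\[
\langle\ell_\nu(v_1),\ell_\nu(v_2)\rangle\ll\frac{T^\epsilon}{T^2(1+|\nu|)}.
\]
\end{lem}

\begin{proof}
For $j=1,2$ and every $k$, we have
\begin{equation}\label{fj}
f_j(x_1+ix_2)\ll_kT^\delta(PT)^{1/2}(1+P|x_1|+T|x_2|)^{-k}.
\end{equation}
Since $P\geq T^\delta$, we may cut $f_1$ off smoothly to the disc $|z|\le\frac12$. The error is negligible by \eqref{fourier} and \eqref{J1}. The function $f_2$ is already supported in this disc.

Apply \eqref{kernel} to both vectors. For $v_2$ we have $v_2[z]=|z|^{-2}f_2(1/z)$, and we invert the two variables of integration. The inner product is then
\[
\ll\int\frac{|f_1(z_1)f_1(z_2)f_2(z_3)f_2(z_4)|}{|z_1-z_2||z_3-z_4|}\,|\mathcal I|\,dz_1\cdots dz_4,
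\]
where
\[
\mathcal I=\int\chi_\nu\Big(\frac{(zz_3-1)(zz_4-1)}{(z-z_1)(z-z_2)}\Big)\frac{dz}{|z-z_1||z-z_2||zz_3-1||zz_4-1|}.
\]
The substitution $\tau=(z-z_1)/(z-z_2)$ gives
\[
|\mathcal I|=\frac{|J(\xi_1,\xi_2)|}{|1-z_2z_3||1-z_2z_4|},\qquad\xi_1=\frac{1-z_1z_3}{1-z_2z_3},\qquad\xi_2=\frac{1-z_1z_4}{1-z_2z_4}.
\]
Here $|\xi_1|,|\xi_2|\asymp1$ and $|\xi_1-\xi_2|\asymp|z_1-z_2||z_3-z_4|$. By Lemma \ref{lem:J} with $\alpha=0$, we have $\mathcal I\ll(1+|\nu|)^{-1}$ up to logarithms. Finally, \eqref{fj} gives
\[
\iint\frac{|f_j(z)f_j(z')|}{|z-z'|}\,dz\,dz'\ll T^{-1+\epsilon}
\]
for $j=1,2$, and the lemma follows.
\end{proof}

\section{Conclusion}\label{sec:concl}

Put $X_1=XT^\delta$. For dyadic $K$ with $1\le K\le X_1$, let
\[
\cF_K=\{\sigma:\ K\le1+|\nu|<2K,\ |\Im(\nu^2)|\le X_1\}\subset\cF(2K,X_1/K).
\]
By Lemmas \ref{lem:triple} and \ref{lem:supp}, the representations outside these sets contribute negligibly to the right hand side of Proposition \ref{prop:cross}. The integrand on the left hand side is nonnegative, so Lemma \ref{lem:lower} gives
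\begin{equation}\label{master}
\int_{\cF(T,P)}|L(\half,\pi_1\times\sigma)|^2d^*\sigma\ll PT^{3+\epsilon}\Big(1+\sum_K\Delta_K\Big),
\end{equation}
where
\[
\Delta_K=\int_{\cF_K}\big|\big\langle\Pi_\sigma|\varphi_1|^2,\Pi_\sigma|\varphi_2|^2\big\rangle\big|\,d\sigma .
\]
The level on the right hand side may be larger than on the left, but it is bounded.

\begin{proof}[Proof of Proposition \ref{the-prop} \textup{(i)}]
Call $\theta\ge0$ acceptable if $M_0(T,P)\ll PT^{3+\theta+\epsilon}$ holds at every level, for all $T,P\ge1$. Some $\theta$ is acceptable by the trivial polynomial bound.

Let $\theta$ be acceptable. Take $\pi_1=1\boxplus1$ and $T^\delta\le P\le T$, so that the left hand side of \eqref{master} is $M_0(T,P)$. The finitely many exceptional $\sigma$ contribute $O(T^\epsilon)$ to $\Delta_1$, by \eqref{size1}. By Lemmas \ref{lem:triple} and \ref{lem:crossterm}, the tempered ones contribute to $\Delta_K$ at most
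\[
\frac{T^\epsilon}{T^2K}\,M_0(2K,X_1/K)\ll T^{-2+\epsilon}XK^{1+\theta}\ll T^{-2+\epsilon}X^{2+\theta}.
\]
Therefore
\[
M_0(T,P)\ll T^{3+\epsilon}\big(P+T^\theta P^{-1-\theta}\big).
\]
The first term dominates when $P\ge P_0:=\max(T^{\theta/(2+\theta)},T^\delta)$. For smaller $P$ we use $M_0(T,P)\le M_0(T,P_0)$, and for $P>T$ we use $M_0(T,P)=M_0(T,T)$. So $\theta/(2+\theta)\le\theta/2$ is acceptable. After finitely many repetitions we reach an acceptable exponent smaller than any given $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{the-prop} \textup{(ii)}]
Now call $\theta\ge0$ acceptable if there is a constant $C$ such that $M_\pi(P)\ll P^C\alpha^{3+\theta+\epsilon}$ holds at every level, for all $\alpha,P\ge1$ and all $\pi\in\cD(\alpha)$ with $\omega^2=1$. Again some $\theta$ is acceptable.

Let $\theta$ be acceptable. Take $\pi_1=\pi$ and $T=\alpha P$, so that $X=\alpha$ and the left hand side of \eqref{master} is $M_\pi(P)$. By Lemma \ref{lem:triple} and \eqref{factor},
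\[
\Delta_K\ll\int_{\cF_K}|L(\half,\sigma)|^{\frac32}|L(\half,\sigma\otimes\eta)|^{\frac12}|L(\half,\sigma\otimes\omega)|\,|L(\half,\pi'\times\sigma)|^{\frac12}\big(h_\nu(v_1)h_\nu(v_2)\big)^{\frac12}d^*\sigma .
\]
We have $\pi'\in\cD(2\alpha)$, $\eta^2=1$ and $\cF_K\subset\cF(2\alpha T^\delta,T^\delta)$. Hence
\[
\int_{\cF_K}|L(\half,\pi'\times\sigma)|^2d^*\sigma\le M_{\pi'}(T^\delta)\ll T^\epsilon\alpha^{3+\theta}.
\]
We apply H\"older's inequality with exponents $\frac83,8,4,4$, together with part (i) and Lemma \ref{lem:size}. For $K\ge2$ this gives
\[
\Delta_K\ll T^\epsilon(\alpha K)^{-3/2}(\alpha K^2)^{3/4}(\alpha^{3+\theta})^{1/4}=T^\epsilon\alpha^{\theta/4}.
\]
For $K=1$ we use \eqref{size1} and $M_0(2,2)\ll1$, and get
\[
\Delta_1\ll T^\epsilon\alpha^{-1}(\alpha^{3+\theta})^{1/4}\le T^\epsilon\alpha^{\theta/4}.
\]
Inserting these bounds into \eqref{master} yields
\[
M_\pi(P)\ll P^5\alpha^{3+\theta/4+\epsilon}.
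\]
Thus $\theta/4$ is acceptable, with $C=5$. Repeating the argument finitely many times completes the proof.
\end{proof}

\end{document}
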